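\documentclass[12pt]{article}
\title{Algebraic Integral Curves of Pfaff Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rque}{Remark}

\def\cit{{\mathbb C}}
\def\rit{{\mathbb R}}
\def\qit{{\mathbb Q}}
\def\zit{{\mathbb Z}}
\def\pit{{\mathbb P}}
\def\0{{\mathcal O}}
\def\dd{{\mathrm d}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\begin{document}
\maketitle
\begin{abstract}
We extend Jouanolou's theorem on differential equations without algebraic
solutions from the plane to Pfaff systems in any dimension, with the optimal
bound. A very general system of twisted 1-forms
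$\theta_i \in H^0(\pit^n, \Omega^1(d_i))$ has an algebraic integral curve, of any
degree and genus, if and only if $\sum (d_i-1) \leq 2n-2$. When
$2\sum(d_i-1) \geq 3n-1$, all its algebraic integral curves lie in the union of
its integral lines. As an application, we obtain complex and real algebraic
contact structures to which no algebraic curve is tangent.
\end{abstract}
\tableofcontents

\section*{Introduction}

The search for algebraic solutions of algebraic differential equations goes back
to Darboux and Poincar\'e. A {\em Pfaff system} on the complex projective space
$\pit^n$ is a collection $\theta = (\theta_1, \dots, \theta_r)$ of twisted 1-forms
$\theta_i \in H^0(\pit^n, \Omega^1(d_i))$, with $d_i \geq 2$. An irreducible
algebraic curve $C \subset \pit^n$ is an {\em integral curve} of $\theta$ if every
$\theta_i$ pulls back to zero on the smooth locus of $C$. A property holds for
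{\em very general} $\theta$ if it holds outside a countable union of proper closed
subvarieties.

J.-P. Jouanolou \cite{Jou} proved that a very general form in
$H^0(\pit^2, \Omega^1(d))$ has no integral curve as soon as $d \geq 4$. A. Lins
Neto and M. Soares \cite{LS} extended this theorem to foliations by curves on
$\pit^n$. S. C. Coutinho and J. V. Pereira \cite{CP} extended it to foliations by
curves on any smooth projective variety, with a large enough twist. In these
results a single leaf passes through a general point, and algebraic leaves are
excluded by studying the singular points of the foliation.

A single Pfaff equation on $\pit^n$ with $n \geq 3$ is of another nature, because
it is underdetermined. Its local analytic solutions depend on arbitrary functions,
and they have no reason to meet the singular points. They can be algebraic in
abundance: R. Bryant \cite{Bry} showed that every compact Riemann surface occurs as
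an integral curve of the contact form in $H^0(\pit^3, \Omega^1(2))$. Jouanolou's
theorem, applied to a plane section, rules out integral hypersurfaces, but it gives
no information on integral curves. To our knowledge it has remained open, for every
$n \geq 3$, whether a very general Pfaff equation of large degree has an integral
curve. We answer this question for all systems and all degrees.

\begin{Thm}[Main theorem]
Let $n \geq 2$, and let $\theta$ be a very general Pfaff system on $\pit^n$ of
degrees $d_1, \dots, d_r \geq 2$. Put $\delta = \sum_i (d_i-1)$.

(i) For every $e$, the integral curves of $\theta$ of degree at most $e$ sweep out a
closed subset which is empty or of dimension at most $2n-1-\delta$.

(ii) The system $\theta$ has an integral curve if and only if $\delta \leq 2n-2$.

(iii) If $2\delta \geq 3n-1$, then every integral curve of $\theta$ is contained in
the union of the integral lines of $\theta$.
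\end{Thm}

Thus a very general form in $H^0(\pit^n, \Omega^1(d))$ has no integral curve exactly
when $d \geq 2n$. For $n=2$ this is Jouanolou's theorem, which we do not use in the
proof. The bound in (i) is attained by lines whenever $n-1 \leq \delta \leq 2n-2$.
On $\pit^3$, for instance, a very general form has no integral curve for $d \geq 6$,
and for $d=5$ it has exactly 115 of them, all lines. The non-existence statement
carries over to every smooth projective variety. It also shows that every closed
co-oriented contact manifold has a model, with a polynomial contact form, in which
no semi-algebraic arc is tangent to the contact distribution.

The proof has two steps. First, logarithmic forms with very general residues show
that no integral curve passes through a very general point of $\pit^m$ when
$m \leq \delta$. Second, we compare $\pit^m$ with its hyperplanes, and gain one in
codimension each time the dimension drops by one. This second step is an
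infinitesimal version of the Grassmannian technique of E. Riedl and D. Yang
\cite{RY1, RY2}, who devised it for rational and entire curves on hypersurfaces. For
(iii) we study the case where the gain is exactly one. Here we adapt an argument of
C. Voisin \cite{Voi}, which was developed for hypersurfaces by H. Clemens and Z. Ran
\cite{ClR} and, in the Grassmannian setting, by I. Coskun and E. Riedl \cite{CoR}.
The residue computation in the first step is classical. Since it does not involve
the genus, the combination of the two steps controls all algebraic curves at once.

The paper is organized as follows.

$\bullet$ Section 1 shows that integral curves survive under specialization, gives
generators for the space of Pfaff systems, and constructs integral lines.

$\bullet$ Section 2 contains the two steps described above and the study of the
extremal case.

$\bullet$ Section 3 proves the main theorem. It then treats other projective
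varieties, contact structures and forms of higher degree.

\section{Preliminaries}

We work over $\cit$, except in Corollary \ref{real}. Let $X$ be a smooth projective
variety with an ample line bundle, which is used to measure degrees. Let $W$ be a
finite-dimensional space of sections of
$\bigoplus_i (\Omega^1_X)^{\otimes a_i} \otimes M_i$, where the $M_i$ are line
bundles. This includes symmetric and exterior forms.

\begin{Def}
An irreducible closed subvariety $Y \subset X$ is {\em integral} for $\theta \in W$
if $\theta$ pulls back to zero on $Y_{reg}$.
\end{Def}

\begin{Lem}\label{closed}
Fix $q, e \geq 1$. Let $I_e \subset W \times X$ be the set of pairs $(\theta, x)$
such that $x$ lies on an integral subvariety for $\theta$ of dimension $q$ and
degree at most $e$. Then $I_e$ is Zariski closed.
\end{Lem}
\begin{proof}
The reduced irreducible subvarieties of dimension $q$ and degree at most $e$ are the
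fibers of a flat family $\mathcal{Y} \to B$, with $B$ of finite type. The pairs
$(\theta,b)$ for which $Y_b$ is not integral form the image of an open subset of the
smooth locus of $W \times \mathcal{Y} \to W \times B$, so they form an open set.
Hence $I_e$ is the image of a closed subset of $W \times \mathcal{Y}$.

Let $(\theta_0, x_0)$ be in the closure of $I_e$. By the above, there are a smooth
pointed curve $(T,0)$, a morphism $t \mapsto (\theta_t, x_t)$ with value
$(\theta_0,x_0)$ at $0$, and an irreducible closed subvariety $S \subset T \times X$
with the following property: for $t \neq 0$, the fiber $S_t$ is an integral
subvariety for $\theta_t$ through $x_t$, of dimension $q$ and degree at most $e$.
Since $S$ is flat over $T$, the point $x_0$ lies on a component $Y$ of $S_0$ of
dimension $q$ and degree at most $e$.

It remains to see that $Y$ is integral for $\theta_0$. Let $\widetilde{S}$ be the
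normalization of $S$, let $f: \widetilde{S} \to X$ be the natural map, and let
$\widetilde{Y} \subset \widetilde{S}$ be a prime divisor above $\{0\} \times Y$.
Near a general point of $\widetilde{Y}$ there are analytic coordinates
$(u, v_1, \dots, v_q)$ in which the map to $T$ is $t = u^k$. The fields
$\partial/\partial v_j$ are tangent to the fibers of this map. So $\theta_t$
vanishes on all tuples of vectors $f_*(\partial/\partial v_j)$ over a dense open
set, and by continuity it also does so along $u=0$. As $\widetilde{Y} \to Y$ is
generically \'etale, $Y$ is integral for $\theta_0$.
\end{proof}

Until the end of section 3.1, we fix $d_1, \dots, d_r \geq 2$ and
$\delta = \sum (d_i-1)$, and we let the dimension $m$ of the projective space vary.
Put
$$V_m = \bigoplus_{i=1}^r H^0(\pit^m, \Omega^1(d_i)), \qquad p = [1:0:\cdots:0].$$
We denote by $Z_{m,e} \subset V_m$ the set of systems having an integral curve of
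degree at most $e$ through $p$. It is closed by Lemma \ref{closed}. For a line
$\ell \subset \pit^m$, the space
$V(\ell) = \bigoplus_i H^0(\ell, \Omega^1_\ell(d_i))$ has dimension $\delta$. We
write $K_\ell$ for the kernel of the restriction $V_m \to V(\ell)$.

Let $\cit^*$ act on $\cit^{m+1}$ by dilations, and let
$R = \sum x_j \partial/\partial x_j$ be the generating vector field. A section of
$\Omega^1(d)$ is the same as a polynomial 1-form $\vartheta$ of weight $d$ on
$\cit^{m+1}$ with $\iota_R \vartheta = 0$. Pulling back by a linear projection, we
see that restriction to any linear subspace is surjective. Cartan's formula gives
\begin{equation}\label{cartan}
\vartheta = \frac{1}{d}\, \iota_R (\dd \vartheta).
\end{equation}

Let $L_m$ be the span of $x_1, \dots, x_m$, that is, the space of linear forms
vanishing at $p$. The lines $\ell$ through $p$ correspond bijectively to the
hyperplanes $L_\ell \subset L_m$, where $L_\ell$ consists of the forms vanishing on
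$\ell$. Let $A_m$ be the space of $r$-tuples of polynomial 1-forms on $\cit^{m+1}$
of weights $d_1-1, \dots, d_r-1$. We define a bilinear map $L_m \times A_m \to V_m$,
component by component, by
$$u * \eta = \iota_R(\dd u \wedge \eta) = u\,\eta - (\iota_R \eta)\, \dd u.$$
It commutes with pull-back by linear maps. For a subspace $L \subset L_m$, we write
$L * A_m$ for the span of the products $u * \eta$ with $u \in L$.

\begin{Lem}\label{span}
We have $V_m = L_m * A_m$, and $K_\ell = L_\ell * A_m$ for every line $\ell$ through
$p$.
\end{Lem}
\begin{proof}
We may assume $r=1$. Every 2-form can be written
$\sum_{j \geq 1} \dd x_j \wedge \eta_j$. Applying this to $\dd\theta$ and using
(\ref{cartan}), we get the first equality.

For the second, the inclusion $L_\ell * A_m \subset K_\ell$ is clear. Choose
coordinates such that $\ell = \{x_2 = \cdots = x_m = 0\}$, and let
$\theta \in K_\ell$. Then $\dd\theta$ pulls back to zero on the plane above $\ell$,
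so
$$\dd\theta = \sum_{j \geq 2} \dd x_j \wedge \eta_j + \sum_{j \geq 2} x_j \beta_j$$
for some 1-forms $\eta_j$ and 2-forms $\beta_j$ of weight $d_1-1$. Since
$\iota_R\iota_R=0$, we have $\iota_R(x_j \beta_j) = x_j * (\iota_R \beta_j)$. We
conclude again by (\ref{cartan}).
\end{proof}

The existence half of the main theorem comes from lines.

\begin{Prop}\label{lines}
Suppose that $\delta \leq 2n-2$. Then every $\theta \in V_n$ has an integral line,
and its integral lines sweep out a set of dimension at least
$\min(n, 2n-1-\delta)$.
\end{Prop}
\begin{proof}
Let $\mathcal{S}$ be the tautological bundle of rank 2 on the Grassmannian of lines.
Restriction to lines turns $\theta$ into a section of
$$\mathcal{E} = \bigoplus_i \Sym^{d_i-2}\mathcal{S}^* \otimes \det \mathcal{S}^*,$$
whose zeros are the integral lines. This bundle has rank $\delta$. It is ample,
because $\mathcal{S}^*$ is globally generated and $\det \mathcal{S}^*$ is ample. By
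a theorem of Fulton and Lazarsfeld (\cite{Laz}, Theorem 7.2.1), a section of an
ample bundle of rank $\delta$ on an irreducible projective variety of dimension at
least $\delta$ has a zero.

Put $c = \min(n, 2n-1-\delta) \geq 1$. The lines meeting a given linear subspace of
codimension $c$ form an irreducible projective variety of dimension
$2n-1-c \geq \delta$, so one of them is integral. The union of the integral lines is
therefore a closed set which meets every linear subspace of codimension $c$. Its
dimension is at least $c$.
\end{proof}

\section{Logarithmic systems and hyperplane sections}
\subsection{Logarithmic systems}

We need systems without integral curves through $p$. For part (iii) of the main
theorem, we must also be able to prescribe their restriction to a line.

\begin{Prop}\label{log}
Suppose that $m \leq \delta$. Let $\ell \subset \pit^m$ be a line through $p$, and
let $\varphi \in V(\ell)$ be non-zero. Then there is a system $\theta \in V_m$ with
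$\theta|_\ell = \varphi$ which has no integral curve through $p$. In particular
$Z_{m,e} \neq V_m$ for all $e$.
\end{Prop}
\begin{proof}
Take $\ell = \{x_2 = \cdots = x_m = 0\}$. We look for $\theta$ in the form
$$\theta_i = h_{i1} \cdots h_{id_i} \sum_{j=1}^{d_i} \lambda_{ij}
\frac{\dd h_{ij}}{h_{ij}}, \qquad h_{ij} = x_0 + a_{ij}x_1 + y_{ij},$$
with $a_{ij} \in \cit$, $y_{ij} \in L_\ell$, $y_{i1}=0$ and
$\sum_j \lambda_{ij} = 0$. The last condition gives $\iota_R\theta_i=0$. We also
require, for each $i$:
\begin{equation}\label{indep}
\text{if } k_1, \dots, k_{d_i} \in \zit \text{ and } \sum_j k_j \lambda_{ij} = 0,
\text{ then } k_1 = \cdots = k_{d_i}.
\end{equation}

We first choose the $a_{ij}$ and $\lambda_{ij}$. If $\varphi_i = 0$, we take all the
$a_{ij}$ equal to $0$, and any $\lambda_{ij}$ of sum zero satisfying (\ref{indep}).
Then $\theta_i|_\ell = 0$.

If $\varphi_i \neq 0$, write $\varphi_i = f(t)\,\dd t$ in the chart $x_0=1$, $x_1=t$,
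where $f \neq 0$ has degree at most $d_i-2$. Take distinct non-zero numbers
$b_1, \dots, b_{d_i}$, put $a_{ij} = -1/b_j$, and let $\lambda_{ij}$ be the residue
at $b_j$ of the form $f(t)\,\dd t/\prod_k (1+a_{ik}t)$. This form is regular at
infinity. Hence $\sum_j \lambda_{ij}=0$, and the partial fraction expansion gives
$\theta_i|_\ell = \varphi_i$. Up to a non-zero factor independent of $j$, we have
$$\lambda_{ij} = \frac{f(b_j)}{\prod_{k \neq j}(b_j-b_k)}.$$
If $k_j \neq k_{j'}$, the corresponding integral combination of these fractions has
a pole along $b_j = b_{j'}$, so it is a non-zero rational function of the $b$'s. Thus
(\ref{indep}) holds for a very general choice of $b_1, \dots, b_{d_i}$.

Next we choose the $y_{ij}$, which do not affect $\theta|_\ell$. Consider the
$\delta$ linear forms
\begin{equation}\label{forms}
h_{ij} - h_{i1} = (a_{ij}-a_{i1})x_1 + y_{ij}, \qquad j \geq 2.
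\end{equation}
Pick $i_0$ with $\varphi_{i_0} \neq 0$ and put $y_{i_0 2} = 0$, so that one of these
forms is a non-zero multiple of $x_1$. Since $\delta-1 \geq m-1$, we can choose the
remaining $y_{ij}$ so that they span $L_\ell$. Then the forms (\ref{forms}) span
$L_m$.

Suppose now that $C$ is an integral curve through $p$, with normalization
$\widetilde{C}$. No $h_{ij}$ vanishes at $p$, so $g_{ij} = h_{ij}/h_{i1}$ is a
non-zero rational function on $\widetilde{C}$, and
$\sum_j \lambda_{ij}\, \dd g_{ij}/g_{ij} = 0$. Taking the residue at a point
$x \in \widetilde{C}$, we find $\sum_j \lambda_{ij} \ord_x(g_{ij}) = 0$. Since
$g_{i1}=1$, condition (\ref{indep}) shows that all these orders are zero. So each
$g_{ij}$ is constant, equal to its value 1 at $p$. Hence all the forms (\ref{forms})
vanish on $C$. This is impossible, as their only common zero is $p$.
\end{proof}

\subsection{Adding a variable}

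Write $z = x_{m+1}$, regard $\pit^m$ as the hyperplane $z=0$ of $\pit^{m+1}$, and
let $\rho: V_{m+1} \to V_m$ be the restriction. For $u \in L_m$, let $g_u$ be the
linear automorphism $(x,z) \mapsto (x, z+u(x))$ of $\cit^{m+2}$. It fixes $p$.

\begin{Def}
Let $Z \subsetneq V_m$ be an irreducible closed subvariety. We denote by
$Z^+ \subset V_{m+1}$ the closure of the image of
$$\Psi: L_m \times \rho^{-1}(Z) \to V_{m+1}, \qquad (u, \theta') \mapsto g_u^*\theta'.$$
For $\theta \in Z_{reg}$ and $\eta \in A_m$, put $Q_\theta = V_m/T_\theta Z$ and
consider the linear map
$$\mu_{\theta,\eta}: L_m \to Q_\theta, \qquad u \mapsto u * \eta \bmod T_\theta Z.$$
We denote by $s(Z)$ the largest rank of the maps $\mu_{\theta,\eta}$.
\end{Def}

The variety $Z^+$ is irreducible and contains $\rho^{-1}(Z)$. An integral curve of
$\rho(\theta')$ is also an integral curve of $\theta'$, and $Z_{m+1,e}$ is closed and
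stable under the $g_u$. Therefore
\begin{equation}\label{up}
Z \subset Z_{m,e} \quad \Longrightarrow \quad Z^+ \subset Z_{m+1,e}.
\end{equation}

\begin{Prop}\label{gain}
We have $s(Z) \geq 1$ and $\codim Z^+ \leq \codim Z - s(Z)$.
\end{Prop}
\begin{proof}
For fixed $\theta \in Z_{reg}$, the images of the maps $\mu_{\theta,\eta}$ span
$Q_\theta$ by Lemma \ref{span}. As $Q_\theta \neq 0$, we get $s(Z) \geq 1$.

Choose $\theta$ and $\eta$ such that $\mu_{\theta,\eta}$ has rank $s(Z)$. Regard them
as forms on $\cit^{m+2}$ by means of the projection $(x,z) \mapsto x$, and put
$\theta' = \theta + z * \eta$. Then $\rho(\theta') = \theta$, so $\theta'$ is a smooth
point of $\rho^{-1}(Z)$. Moreover
$$g_u^*\theta' = \theta' + u * \eta.$$
The image of the differential of $\Psi$ at $(0,\theta')$ is thus spanned by
$\rho^{-1}(T_\theta Z)$ and the vectors $u * \eta$ with $u \in L_m$. It has
codimension $\codim Z - s(Z)$ in $V_{m+1}$, and its dimension is a lower bound for
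$\dim Z^+$.
\end{proof}

For lines, the implication (\ref{up}) has a converse.

\begin{Lem}\label{down}
If $m < \delta$ and $Z^+ \subset Z_{m+1,1}$, then $Z \subset Z_{m,1}$.
\end{Lem}
\begin{proof}
Let $\theta \in Z$, and let $\ell \subset \pit^{m+1}$ be a line through $p$ which is
not contained in $\pit^m$. The form $z|_\ell$ spans the linear forms on $\ell$
vanishing at $p$. By Lemma \ref{span} applied to $\ell$, the subspace
$z * A_{m+1} \subset \ker\rho$ maps onto $V(\ell)$. So the systems in
$\rho^{-1}(\theta)$ for which $\ell$ is integral form an affine subspace of
codimension $\delta$. These lines $\ell$ depend on $m < \delta$ parameters, so none
of them is integral for a general $\theta' \in \rho^{-1}(\theta)$. But $\theta'$
belongs to $Z^+$ and hence has an integral line through $p$. This line lies in
$\pit^m$, and it is integral for $\theta$.
\end{proof}

\subsection{The case of rank one}

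The next proposition is the counterpart, for Pfaff systems, of the integrability
argument of \cite{Voi} and of the description of 1-clustered families in
\cite{CoR}.

\begin{Prop}\label{rankone}
Let $m \geq 2$, and let $Z \subset V_m$ be an irreducible closed subvariety of
codimension at least 2 with $s(Z)=1$. Then for every $\theta \in Z_{reg}$ there is a
line $\ell$ through $p$ such that $\theta + K_\ell \subset Z$.
\end{Prop}
\begin{proof}
For $\theta \in Z_{reg}$, the maps $\mu_{\theta,\eta}$ form a vector space of linear
maps of rank at most one. In such a space, the non-zero elements all have the same
image or all have the same kernel. Their images span $Q_\theta$, which has dimension
at least 2, so they have the same kernel. This kernel is a hyperplane
$L_{\ell(\theta)}$ for a unique line $\ell(\theta)$ through $p$. By Lemma \ref{span},
\begin{equation}\label{tangent}
K_{\ell(\theta)} \subset T_\theta Z.
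\end{equation}
Locally on $Z_{reg}$, the hyperplane $L_{\ell(\theta)}$ is the kernel of
$\mu_{\theta,\eta}$ for one fixed $\eta$. So $\theta \mapsto \ell(\theta)$ is a
morphism.

\medskip
{\em Claim:} the differential of this morphism at $\theta$ vanishes on
$K_{\ell(\theta)}$.

\medskip
Fix $\theta_0 \in Z_{reg}$. Choose coordinates such that, for $\theta$ near
$\theta_0$, the line $\ell(\theta)$ is given by $x_j = c_j(\theta)x_1$ for
$2 \leq j \leq m$, with $c_j(\theta_0) = 0$. To
$\alpha = (\alpha_2, \dots, \alpha_m) \in A_m^{\oplus (m-1)}$ we attach
$$\xi_\alpha(\theta) = \sum_{j \geq 2} \bigl(x_j - c_j(\theta)x_1\bigr) * \alpha_j.$$
By (\ref{tangent}), this is a vector field tangent to $Z$ near $\theta_0$. As $\alpha$
varies, $\xi_\alpha(\theta_0)$ runs through $K_{\ell(\theta_0)}$. Let
$\gamma_j(\alpha)$ be the derivative of $c_j$ at $\theta_0$ in the direction
$\xi_\alpha(\theta_0)$. We have to show that the linear map
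$\gamma = (\gamma_2, \dots, \gamma_m)$ is zero.

The Lie bracket of two of these fields is tangent to $Z$, and
$$[\xi_\alpha, \xi_\beta](\theta_0) = \sum_j \gamma_j(\beta)\, x_1 * \alpha_j
 - \sum_j \gamma_j(\alpha)\, x_1 * \beta_j .$$
Let $\pi: A_m \to Q_{\theta_0}$ send $\eta$ to the class of $x_1 * \eta$. It is
surjective by Lemma \ref{span} and (\ref{tangent}), and we have obtained
\begin{equation}\label{sym}
\sum_j \gamma_j(\alpha)\,\pi(\beta_j) = \sum_j \gamma_j(\beta)\,\pi(\alpha_j)
\qquad \text{for all } \alpha, \beta.
\end{equation}
Let $U \subset \cit^{m-1}$ be the image of $\gamma$. The linear map
$$A_m^{\oplus (m-1)} \to \Hom(U, Q_{\theta_0}), \qquad
\beta \mapsto \Bigl(v \mapsto \sum_j v_j\, \pi(\beta_j)\Bigr)$$
is surjective because $\pi$ is. By (\ref{sym}) it vanishes on $\ker\gamma$, so it
factors through $U$. Hence
$\dim U \geq \dim U \cdot \dim Q_{\theta_0} \geq 2\dim U$. This forces $U=0$ and
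proves the claim.

The claim holds at every point of $Z_{reg}$, so the functions $c_j$ are constant
along the trajectories of $\xi_\alpha$. On the trajectory through $\theta_0$ they are
zero, and the velocity is the constant vector $\xi_\alpha(\theta_0)$. Thus
$\theta_0 + \tau\,\xi_\alpha(\theta_0)$ lies in $Z$ for small $\tau$, and then for
all $\tau \in \cit$ since $Z$ is Zariski closed. This gives
$\theta_0 + K_{\ell(\theta_0)} \subset Z$.
\end{proof}

\begin{Cor}\label{online}
Let $2 \leq m \leq \delta$, and let $Z \subset Z_{m,e}$ be an irreducible closed
subvariety of codimension at least 2 in $V_m$. If $s(Z)=1$, then
$Z \subset Z_{m,1}$.
\end{Cor}
\begin{proof}
Let $\theta \in Z_{reg}$, and let $\ell$ be the line given by Proposition
\ref{rankone}. Every system with the same restriction to $\ell$ as $\theta$ belongs to
$Z$, so it has an integral curve through $p$. By Proposition \ref{log}, this is
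possible only if $\theta|_\ell = 0$. Hence $Z_{reg}$ is contained in the closed set
$Z_{m,1}$.
\end{proof}

\section{Integral curves of very general systems}
\subsection{Main theorem}

We first collect the results of section 2 in one estimate.

\begin{Prop}\label{codim}
Suppose that $2 \leq n \leq \delta$, and let $Z$ be an irreducible component of
$Z_{n,e}$. Then $\codim Z \geq \delta-n+1$. If $Z$ is not contained in $Z_{n,1}$,
then $\codim Z \geq 2(\delta-n)+1$.
\end{Prop}
\begin{proof}
Put $Z_n = Z$ and $Z_{m+1} = Z_m^+$ for $n \leq m < \delta$. By (\ref{up}) we have
$Z_m \subset Z_{m,e}$ at each step. So $Z_m \neq V_m$ for $m \leq \delta$ by
Proposition \ref{log}, and the construction makes sense. Let $k_m$ be the codimension
of $Z_m$ in $V_m$. We have $k_\delta \geq 1$, and Proposition \ref{gain} gives
$$k_m \geq k_{m+1} + s(Z_m) \geq k_{m+1}+1 \qquad (n \leq m < \delta).$$
The first assertion follows. We also see that $k_m \geq 2$ for $m < \delta$.

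Suppose that $s(Z_m) = 1$ for some $m$ with $n \leq m < \delta$. Then
$Z_m \subset Z_{m,1}$ by Corollary \ref{online}. Applying Lemma \ref{down} $m-n$
times, we get $Z \subset Z_{n,1}$. So if $Z \not\subset Z_{n,1}$, all the $s(Z_m)$ are
at least 2, and $k_n \geq 2(\delta-n)+1$.
\end{proof}

For $\theta \in V_n$, let $\Sigma_e(\theta) \subset \pit^n$ be the union of the
integral curves of degree at most $e$. It is closed by Lemma \ref{closed}.

\begin{Thm}[Main theorem]\label{main}
Let $n \geq 2$, and let $\theta \in V_n$ be very general.

(i) For every $e$, the set $\Sigma_e(\theta)$ is empty or of dimension at most
$2n-1-\delta$.

(ii) The system $\theta$ has an integral curve if and only if $\delta \leq 2n-2$.

(iii) If $2\delta \geq 3n-1$, then $\Sigma_e(\theta) = \Sigma_1(\theta)$ for every $e$.
\end{Thm}
\begin{proof}
Let $I_e \subset V_n \times \pit^n$ be the closed set of Lemma \ref{closed}, with
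$q=1$. Its fiber over $\theta$ is $\Sigma_e(\theta)$, and its fiber over $p$ is
$Z_{n,e}$. It is stable under $GL_{n+1}$, so all its fibers over $\pit^n$ are
isomorphic. It suffices to prove (i) and (iii) for fixed $e$ and for $\theta$ in a
dense open subset of $V_n$ depending on $e$.

(i) There is nothing to prove if $\delta < n$. Otherwise Proposition \ref{codim} gives
$$\dim I_e \leq \dim V_n + n - (\delta-n+1) = \dim V_n + 2n-1-\delta.$$
So the general fiber of $I_e \to V_n$ is empty or has dimension at most
$2n-1-\delta$.

(ii) If $\delta \geq 2n-1$, then by (i) no $\Sigma_e(\theta)$ can contain a curve. The
converse is Proposition \ref{lines}.

(iii) The hypothesis implies $\delta \geq n$ and $2(\delta-n)+1 \geq n$. By
Proposition \ref{codim}, the set $Z_{n,e} \setminus Z_{n,1}$ has codimension at least
$n$ in $V_n$. Hence $\dim(I_e \setminus I_1) \leq \dim V_n$, and
$\Sigma_e(\theta) \setminus \Sigma_1(\theta)$ is finite for general $\theta$. Since
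$\Sigma_1(\theta)$ is closed, it contains every irreducible curve in
$\Sigma_e(\theta)$.
\end{proof}

\begin{Cor}
Suppose that $n \geq 3$ and $\delta = 2n-2$. Then the integral curves of a very general
$\theta \in V_n$ are all lines. Their number is the degree of $c_{2n-2}(\mathcal{E})$,
where $\mathcal{E}$ is the bundle in the proof of Proposition \ref{lines}.
\end{Cor}
\begin{proof}
The bundle $\mathcal{E}$ is generated by $V_n$, and its rank equals the dimension of
the Grassmannian. So a general section has $\deg c_{2n-2}(\mathcal{E})$ zeros, all
reduced. As $2\delta = 4n-4 \geq 3n-1$, every integral curve lies in this finite union
of lines.
\end{proof}

{\em Example:} Take one form in $H^0(\pit^3, \Omega^1(5))$. If $a, b$ are the Chern
roots of $\mathcal{S}^*$, then
$$\begin{aligned}
c_4(\mathcal{E}) &= (4a+b)(3a+2b)(2a+3b)(a+4b) \\
&= 24(a+b)^4 + 58(a+b)^2ab + 9a^2b^2,
\end{aligned}$$
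which has degree $48+58+9 = 115$. A very general such form therefore has exactly 115
integral curves.

\begin{Rque}
Part (iii) describes all the integral curves in its range. An integral curve which is
not a line is the image of a multisection of a ruled surface $S \to B$ whose fibers
map to integral lines. The pull-back of $\theta$ to $S$ vanishes in the direction of
the fibers. Hence a multisection is integral exactly when it lies in the zero locus
of this pull-back.
\end{Rque}

\begin{Rque}
The proof removes countably many subvarieties from $V_n$. It does not produce a system
without integral curves defined over a number field.
\end{Rque}

\subsection{Other projective varieties}

\begin{Thm}
Let $X$ be a smooth projective variety of dimension $n \geq 2$, and let $H$ be an ample
and globally generated line bundle on $X$.

(1) If $d_1, \dots, d_r \geq 2$ and $\sum(d_i-1) \geq 2n-1$, then a very general element
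of $\bigoplus_i H^0(X, \Omega^1_X \otimes H^{d_i})$ has no integral curve.

(2) If $a \geq 1$ and $d \geq 2na$, then a very general element of
$H^0(X, \Sym^a\Omega^1_X \otimes H^d)$ has no integral curve.
\end{Thm}
\begin{proof}
By Lemma \ref{closed} and the properness of $X$, the elements having an integral curve
of degree at most $e$ form a closed set. So it is enough to find one element without
integral curves in each case.

Choose a finite morphism $f: X \to \pit^n$ with $f^*\0(1) = H$. Any irreducible curve
$C \subset X$ is generically \'etale over the curve $f(C)$. Hence, if $C$ is integral
for $f^*\theta$, then $f(C)$ is integral for $\theta$. Now (1) follows from Theorem
\ref{main}.

For (2), write $d = d_1 + \cdots + d_a$ with all $d_i \geq 2n$. By (1) there are forms
$\theta_i \in H^0(X, \Omega^1_X \otimes H^{d_i})$, none of which has an integral curve.
Their symmetric product has none either.
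\end{proof}

\subsection{Contact structures}

By Darboux's theorem, all contact structures of a given dimension are locally
isomorphic in the analytic category. The standard one, $\dd z - \sum y_j\, \dd x_j = 0$,
has many algebraic integral curves through every point. Our theorem shows that an
algebraic contact structure may have none at all.

\begin{Cor}
For every $k \geq 1$, there is a smooth affine variety of dimension $2k+1$ with an
algebraic contact structure to which no algebraic curve is tangent. In particular it
contains no algebraic Legendrian subvariety.
\end{Cor}
\begin{proof}
Let $n = 2k+1$ and $d = 2n$, and let $\theta \in H^0(\pit^n, \Omega^1(d))$ be very
general. Then $\theta \wedge (\dd\theta)^k$ defines a section of $\0((k+1)(d-2))$.
This section is non-zero, because it is non-zero for the product of $x_0^{d-2}$ with
the standard contact form. The complement of its zero divisor is affine, and $\theta$
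defines a contact structure on it. The closure of an irreducible algebraic curve
tangent to this structure would be an integral curve of $\theta$, which contradicts
Theorem \ref{main}.
\end{proof}

Over the reals we obtain compact examples. A {\em Nash submanifold} of $\rit^n$ is a
real analytic submanifold which is semi-algebraic.

\begin{Cor}\label{real}
Let $M$ be a closed smooth manifold of dimension at least 3 with a contact form
$\alpha$. Then $M$ can be embedded as a Nash submanifold of some $\rit^n$, and there is
a polynomial 1-form $\theta$ on $\rit^n$, such that:

(1) $\theta|_M$ is a contact form whose kernel is isotopic to $\ker\alpha$;

(2) no non-constant semi-algebraic arc of class $C^1$ in $M$ is tangent to
$\ker\theta$.
\end{Cor}
\begin{proof}
By Nash's theorem \cite{Nas}, every closed smooth manifold is diffeomorphic to a Nash
submanifold of some $\rit^n$. Extend $\alpha$ to a smooth form on $\rit^n$, and
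approximate it near $M$, in the $C^1$ topology, by a polynomial form
$\sum_j a_j\, \dd x_j$. Choose $d \geq 2n$ such that $\deg a_j \leq d-2$ for all $j$,
and homogenize the $a_j$ in degree $d-2$. Our polynomial form is then the restriction
to $x_0=1$ of the real element $\sum_j a_j (x_0\, \dd x_j - x_j\, \dd x_0)$ of
$H^0(\pit^n, \Omega^1(d))$.

A proper complex subvariety of this space meets its real points in a set of measure
zero. So by Theorem \ref{main}, an arbitrarily small real perturbation gives a form
$\theta$ without complex integral curves. If the approximations are close enough, the
segment from $\alpha$ to $\theta|_M$ consists of contact forms. On a closed manifold,
the members of a smooth path of contact structures are isotopic by Gray's theorem
\cite{Gra}. This proves (1).

A non-constant semi-algebraic arc contains an open piece of the real smooth locus of an
irreducible algebraic curve. If the arc were tangent to $\ker\theta$, the pull-back of
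$\theta$ to that curve would have infinitely many zeros. The curve would then be
integral, which proves (2).
\end{proof}

\subsection{Forms of higher degree}

The proof of Theorem \ref{main} (i) also applies to exterior forms of any degree. We do
not claim that the following bound is optimal for all $q$.

\begin{Thm}
Let $1 \leq q \leq n-1$ and $d \geq 2n-q+1$. Then a very general element of
$H^0(\pit^n, \Omega^q(d))$ has no integral subvariety of dimension $q$.
\end{Thm}
\begin{proof}
In this proof we put $V_m = H^0(\pit^m, \Omega^q(d))$, we let $A_m$ be the space of
polynomial $q$-forms of weight $d-1$, and we keep the formula
$u * \eta = \iota_R(\dd u \wedge \eta)$. Let $Z_{m,e} \subset V_m$ be the set of forms
having an integral subvariety of dimension $q$ and degree at most $e$ through $p$. It
is closed by Lemma \ref{closed}, so (\ref{up}) holds. Every $(q+1)$-form can be written
$\sum_{j \geq 1} \dd x_j \wedge \eta_j$, so (\ref{cartan}) gives $V_m = L_m * A_m$. The
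proof of Proposition \ref{gain} uses only this equality and the compatibility of $*$
with linear maps, so that proposition holds too.

Let us show that $Z_{m,e} \neq V_m$ for $n \leq m \leq d-1$. Put $y_j = (x_0+x_j)/x_0$
for $1 \leq j \leq m$. For a subset $J \subset \{1, \dots, m\}$ with $q$ elements, put
$\omega_J = \bigwedge_{j \in J} \dd y_j/y_j$. Choose complex numbers $\lambda_J$ which
are linearly independent over $\qit$. The form $\omega = \sum \lambda_J \omega_J$ has
at most simple poles along $m+1$ hyperplanes, so
$$\theta = x_0^{d-m} \prod_{j=1}^m (x_0+x_j) \cdot \omega$$
belongs to $V_m$.

Let $Y$ be an irreducible subvariety of dimension $q$ through $p$. Let $Y^\circ$ be the
dense open subset of $Y_{reg}$ on which all the $y_j$ are defined and non-zero. For
some $J_0$, the map $(y_j)_{j \in J_0}: Y^\circ \to (\cit^*)^q$ is dominant, hence
finite \'etale over the complement of a hypersurface. Choose a compact torus
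$\{|y_j| = r_j,\ j \in J_0\}$ on which one monomial of the equation of this
hypersurface dominates the sum of the others. This torus misses the hypersurface, so
its preimage is a compact oriented $q$-manifold $\Gamma \subset Y^\circ$. The numbers
$(2\pi i)^{-q}\int_\Gamma \omega_J$ are integers, and the one for $J_0$ is non-zero.
Therefore $\int_\Gamma \omega \neq 0$, and $Y$ is not integral for $\theta$.

Applying Proposition \ref{gain} from $m=n$ up to $m=d-1$, we now get
$\codim Z_{n,e} \geq d-n$. As in the proof of Theorem \ref{main} (i), the integral
subvarieties of dimension $q$ and degree at most $e$ of a general form sweep out a set
of dimension at most $2n-d < q$. So there are none.
\end{proof}

\begin{thebibliography}{RY2}
\bibitem[Bry]{Bry} R. Bryant, {\em Conformal and minimal immersions of compact surfaces
into the 4-sphere}, J. Differential Geom. 17 (1982), 455--473.

\bibitem[ClR]{ClR} H. Clemens, Z. Ran, {\em Twisted genus bounds for subvarieties of
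generic hypersurfaces}, Amer. J. Math. 126 (2004), 89--120.

\bibitem[CoR]{CoR} I. Coskun, E. Riedl, {\em Clustered families and applications to
Lang-type conjectures}, Proc. London Math. Soc. 125 (2022), 1353--1376.

\bibitem[CP]{CP} S. C. Coutinho, J. V. Pereira, {\em On the density of algebraic
foliations without algebraic invariant sets}, J. Reine Angew. Math. 594 (2006),
117--135.

\bibitem[Gra]{Gra} J. W. Gray, {\em Some global properties of contact structures}, Ann.
of Math. 69 (1959), 421--450.

\bibitem[Jou]{Jou} J.-P. Jouanolou, {\em \'Equations de Pfaff alg\'ebriques}, Lecture
Notes in Math. 708, Springer, 1979.

\bibitem[Laz]{Laz} R. Lazarsfeld, {\em Positivity in algebraic geometry II}, Springer,
2004.

\bibitem[LS]{LS} A. Lins Neto, M. G. Soares, {\em Algebraic solutions of one-dimensional
foliations}, J. Differential Geom. 43 (1996), 652--673.

\bibitem[Nas]{Nas} J. Nash, {\em Real algebraic manifolds}, Ann. of Math. 56 (1952),
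405--421.

\bibitem[RY1]{RY1} E. Riedl, D. Yang, {\em Rational curves on general type
hypersurfaces}, J. Differential Geom. 116 (2020), 393--403.

\bibitem[RY2]{RY2} E. Riedl, D. Yang, {\em Applications of a Grassmannian technique to
hyperbolicity, Chow equivalency, and Seshadri constants}, J. Algebraic Geom. 31 (2022),
1--12.

\bibitem[Voi]{Voi} C. Voisin, {\em On a conjecture of Clemens on rational curves on
hypersurfaces}, J. Differential Geom. 44 (1996), 200--213; correction, ibid. 49 (1998),
601--611.
\end{thebibliography}
\end{document}
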